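\documentclass{article}
\usepackage{amsfonts,amsmath,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\renewcommand{\Pr}{{\mathbf P}}
\newcommand{\ex}{{\mathbf E}}
\newcommand{\nae}{r^{\mathrm{NAE}}}
\newcommand{\xor}{r^{\mathrm{XOR}}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{The Threshold for Random $k$-SAT Exceeds $2^k\log 2-2.1$ for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r_k$ be the satisfiability threshold of random $k$-CNF formulas. Its value
is known when $k$ exceeds an unspecified constant, but the best lower bounds
available for a given $k$ fall short of $2^k\log 2$ by an amount of order $k$.
We prove that $r_k>2^k\log 2-2.1$ for every $k\ge3$. The proof rests on a
comparison: a random formula is at least as likely to be satisfiable as a random
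Not-All-Equal formula with half as many constraints, or a random linear system
with $2^{k-1}$ times fewer.

For small $k$ we obtain $r_3\ge3.67$, $r_4\ge9.04$ and $r_5\ge20.23$, where the
previous bounds were $3.52$, $8.09$ and $18.91$. Together with known upper
bounds, our results place $r_k$ in an explicit interval of length less than $1$
for every $k\geq 3$.
\end{abstract}

\section{Introduction}

By a $k$-clause on $n$ Boolean variables we mean an ordered disjunction of $k$
literals, repetitions allowed. Write $C_k$ for the set of these $(2n)^k$ clauses
and $F_k(n,m)$ for the conjunction of $\lfloor m\rfloor$ independent uniform
members of $C_k$. We keep $k$ fixed and let $n\to\infty$. An event holds
\emph{with high probability} (w.h.p.) if its probability tends to $1$, and
\emph{with uniformly positive probability} if the lower limit of its probability
is positive. Logarithms are natural. Set
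\[
r_k=\sup\{r: F_k(n,rn)\mbox{ is satisfiable w.h.p.}\}\enspace .
\]

Counting satisfying assignments shows that $r_k\le 2^k\log2$. Achlioptas and
Peres~\cite{AP} proved that
\begin{equation}\label{eq:AP}
r_k\ge 2^k\log2-(k+1)\frac{\log2}{2}-1-\delta_k\enspace ,\qquad \delta_k\to0\enspace .
\end{equation}
Our main result removes the term linear in $k$ and has no unspecified quantity.

\begin{theorem}\label{thm:main}
For every $k\ge3$,
\[
r_k>2^k\log2-2.1\enspace .
\]
\end{theorem}

The next theorem gives a better constant for all $k\ge 6$. Its second part does
better still for small $k$.

\begin{theorem}\label{thm:sharp}
For every $k\ge3$,
\[
r_k\ \ge\ t_k\ \equiv\ 2^k\log2-(1+\log2)-\tfrac23\,k^22^{-k}\enspace .
\]
Moreover $r_3\ge3.67$, $r_4\ge9.04$, $r_5\ge20.23$, $r_6\ge42.48$ and
$r_7\ge86.9$.
\end{theorem}

Ding, Sly and Sun~\cite{DSS} determined $r_k$ exactly for all $k\ge k_0$, where
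$k_0$ is an unspecified constant. In that range no lower bound can be improved,
and $t_k$ is below the true value by about $(1+\log2)/2$. Our contribution
concerns the values of $k$ that their theorem is not known to cover, and at
present this includes every particular value. To our knowledge,
Theorem~\ref{thm:sharp} improves the best explicit lower bound for each $k\ge3$.
The record for $k=3$ dated from 2003.

The table sets our bounds against the earlier ones~\cite{AP,GLX,HS,KKL,V07} and
against the upper bounds of Achlioptas and Vorobyev~\cite{AV}.
\[
\begin{array}{c|ccccccc}
k & 3&4&5&6&7&10&20\\ \hline
\mbox{Upper bound}          &4.27&9.94&21.12&43.38&87.79&708.92&726{,}816.66\\
\mbox{Our lower bound}      &3.67&9.04&20.23&42.48&86.90&708.02&726{,}815.80\\
\mbox{Previous lower bound} &3.52&8.09&18.91&40.81&84.87&704.94&726{,}809
\end{array}
\]
It is also shown in~\cite{AV} that $r_8<176.55$, $r_9<354.02$ and
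$r_k<2^k\log2-(1+\log2)/2$ for $k\ge10$. So the upper and lower bounds now differ
by less than $1$ for every $k\ge3$.

Both theorems come from a comparison with two more symmetric problems. A random
\emph{Not-All-Equal (NAE) constraint} consists of $k$ independent uniform
literals, and demands that at least one be true and at least one false. A random
\emph{XOR constraint} prescribes a uniformly random value for the sum modulo $2$
of $k$ independent uniform variables. Let $\nae_k$ be the supremum of those
$\alpha$ for which $\lfloor\alpha n\rfloor$ independent NAE constraints are
satisfiable with uniformly positive probability. Define $\xor_k$ in the same way.

\begin{theorem}\label{thm:compare}
For every $k\ge3$,
\[
r_k\ge2\,\nae_k\enspace ,\qquad r_k\ge2^{k-1}\,\xor_k\enspace ,\qquad
r_{k+1}\ge2\,r_k\enspace .
\]
\end{theorem}

\subsection{Background}

Friedgut~\cite{Fri} showed that the probability of satisfiability drops sharply
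around a density that may depend on $n$. We use his theorem in the following
form, which is Corollary~1 of~\cite{AP}.

\begin{corollary}[Friedgut]\label{cor:boost}
Let $k\ge2$. Then $r_k\ge r$ whenever $F_k(n,rn)$ is satisfiable with uniformly
positive probability.
\end{corollary}

Achlioptas and Moore~\cite{AM} applied the second moment method to NAE formulas
and obtained $\nae_k\ge2^{k-1}\log2-(1+\log2)/2-o(1)$. Through the trivial
inequality $r_k\ge\nae_k$ this gave $r_k$ up to a factor of $2$. Achlioptas and
Peres~\cite{AP} removed that factor by weighting the satisfying assignments of
the $k$-SAT formula itself. Vorobyev~\cite{V07} and Gao, Liu and Xu~\cite{GLX}
tuned the weights for small $k$. The bound $r_3\ge3.52$ is algorithmic, and is
due to Hajiaghayi and Sorkin~\cite{HS} and to Kaporis, Kirousis and
Lalas~\cite{KKL}.

For large $k$, Coja-Oghlan and Panagiotou~\cite{CP16} proved that
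$r_k=2^k\log2-(1+\log2)/2+o(1)$, with an error term that is not made explicit.
Ding, Sly and Sun~\cite{DSS} then confirmed, for $k\ge k_0$, the value predicted
by the cavity method~\cite{MMZ}.

In 2026 Carenini~\cite{Car} proved the satisfiability threshold conjecture for
all $k\ge3$, so that $F_k(n,rn)$ is w.h.p.\ unsatisfiable for $r>r_k$. Another
proof appears in~\cite{OAI}. Panchenko~\cite{Pan} characterized $r_k$ by a
variational formula, in which each trial function can certify an upper bound.
After Vorobyev~\cite{V26} proved $r_3\le4.268$, Achlioptas and
Vorobyev~\cite{AV} showed that the cavity prediction is an upper bound for every
$k\ge3$. Our proofs use none of these recent results. Besides
Corollary~\ref{cor:boost}, they rely only on the threshold for random
$3$-XORSAT~\cite{DM,PS}, and on that only for $k=3$.

Section~\ref{sec:outline} explains the idea and its sources.
Section~\ref{sec:ground} reduces the theorems to four lemmas, which are proved in
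Sections~\ref{sec:tie}--\ref{sec:small}. Section~\ref{sec:conc} discusses the
limits of the method.

\section{Outline and heuristics}\label{sec:outline}

\subsection{The price of balance}

The second moment method fails for the plain number of satisfying assignments,
because these assignments tend to agree with the majority sign of each variable
and hence with one another. The remedy in~\cite{AP} is to count only assignments
that make about half of all literal occurrences true. Such assignments are
atypical, and insisting on them causes the term linear in $k$ in~\eqref{eq:AP}.

An NAE formula has no majority signs. Each NAE constraint is the conjunction of a
clause $c$ and the clause $\bar c$ obtained by negating all its literals. An NAE
formula with $m$ constraints is therefore a $k$-CNF formula with $2m$ clauses,
balanced by construction. This kind of balance is cheap. The expected number of
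solutions becomes small at clause density
\[
\frac{\log2}{-\log(1-2^{-k})}=2^k\log2-\frac{\log2}{2}+o(1)
\quad\mbox{and}\quad
\frac{2\log2}{-\log(1-2^{1-k})}=2^k\log2-\log2+o(1)
\]
for independent clauses and for complementary pairs, respectively. To profit from
this we need to know that $2m$ independent clauses are no harder to satisfy than
$m$ complementary pairs.

\subsection{Tying clauses together}

No assignment falsifies both $c$ and $\bar c$. Suppose that the rest of the
formula is satisfiable, and that $c$ and $\bar c$ together would destroy all its
solutions. If the two clauses are present or absent together, then the formula
survives only when both are absent. If they are decided independently, then any
one solution survives as soon as the single clause it falsifies is absent. So
independence can only help. The same reasoning applies to any family of clauses
no two of which can be false at once.

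The resulting Lemma~\ref{lem:tie} is a special case of McDiarmid's clutter
percolation theorem~\cite{McD}, best known as a means of comparing directed and
undirected random graphs. Exchanging constraints one at a time is also the basis
of the interpolation method~\cite{BGT,FL} and of Carenini's comparison of short
and full clauses~\cite{Car}. What we believe to be new is the use of this lemma
to pass from NAE and XOR formulas to $k$-SAT.

\subsection{Weighting the tied formula}

It remains to bound $\nae_k$. For $k\ge8$ we redo the calculation of~\cite{AM}
with explicit error terms. For $4\le k\le7$ we give each constraint a weight, as
in~\cite{AP,GLX,V07}. Since balance is now automatic, the weights are free to
reduce the remaining correlations. For $k=3$, XOR constraints give the better
bound.

\section{Groundwork}\label{sec:ground}

Call a set of clauses a \emph{block} if every assignment falsifies at most one of
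its members. Fix a partition of $C_k$ into blocks and a number $p\in[0,1]$. In
the \emph{free} formula, each clause is present with probability $p$,
independently of the others. In the \emph{tied} formula, each block is present in
its entirety with probability $p$ and is otherwise absent, independently of the
other blocks.

\begin{lemma}\label{lem:tie}
The free formula is at least as likely to be satisfiable as the tied formula.
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{thm:compare}.}
Consider partitions of $C_k$ into blocks of a common size $b$. Suppose that
$\lfloor\alpha n\rfloor$ independent uniform blocks are satisfiable with
uniformly positive probability. We claim that
\begin{equation}\label{eq:transfer}
r_k\ge b\alpha\enspace .
\end{equation}
Fix $0<r<r'<b\alpha$ and let $p=1-\exp(-r'n/(2n)^k)$. Up to repetitions, the tied
formula consists of a Poisson number of independent uniform blocks, with mean
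$r'n/b$. Likewise, the free formula consists of a Poisson number of independent
uniform clauses, with mean $r'n$. The first number is w.h.p.\ at most $\alpha n$,
and the second is w.h.p.\ at least $rn$. Since deleting clauses preserves
satisfiability, Lemma~\ref{lem:tie} gives
\[
\Pr[F_k(n,rn)\mbox{ is satisfiable}]\ \ge\
\Pr[\,\lfloor\alpha n\rfloor\mbox{ random blocks are satisfiable}]-o(1)\enspace .
\]
Corollary~\ref{cor:boost} yields $r_k\ge r$, and letting $r\uparrow b\alpha$
proves~\eqref{eq:transfer}.

Among the $2^k$ clauses on a given ordered tuple of variables, every assignment
falsifies exactly one, even if the tuple has repetitions. Hence any set of
clauses on one tuple is a block. We use three partitions.
\begin{itemize}
\item Pair each $c$ with $\bar c$. Then $b=2$, and a random block is a random NAE
constraint.
\item Group the clauses on each tuple by the parity of their number of negations.
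Then $b=2^{k-1}$, and a random block is a random XOR constraint.
\item Pair the clauses of $C_{k+1}$ that differ only in the sign of the last
literal. Then $b=2$, and a random block is equivalent to a random $k$-clause.
\end{itemize}
The three inequalities follow from~\eqref{eq:transfer}, the last with $k+1$ in
place of $k$. \qed

\subsection{The first moment}

From here on, $j$ ranges over the even integers in $[2,k]$. Choose real numbers
$a_j$ with
\begin{equation}\label{eq:norm}
\sum_j\binom kj a_j=1\enspace ,
\end{equation}
and for $v\in\{-1,+1\}^k$ let
\[
w(v)=1-\sum_j a_j\sum_{T\subseteq\{1,\dots,k\},\ |T|=j}\ \prod_{i\in T}v_i\enspace .
\]
By~\eqref{eq:norm}, $w$ vanishes at the two constant vectors. For an assignment
$\sigma$ and an NAE constraint $c$, let $v(\sigma,c)$ have $i$th coordinate $+1$
or $-1$ according as the $i$th literal of $c$ is true or false under $\sigma$.
Given $m$ independent random NAE constraints, put
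\[
X=\sum_\sigma\prod_c w(v(\sigma,c))\enspace .
\]
If $X\neq0$, then some assignment satisfies all the constraints. For fixed
$\sigma$ the vector $v(\sigma,c)$ is uniform, so each factor has mean $1$ and
$\ex[X]=2^n$.

\subsection{The second moment}

Suppose that $\sigma$ and $\tau$ agree on $(1+\rho)n/2$ variables. The $k$ pairs
$(v_i(\sigma,c),v_i(\tau,c))$ are independent, and each consists of two uniform
signs with correlation $\rho$. Therefore
\[
\ex\bigl[w(v(\sigma,c))\,w(v(\tau,c))\bigr]=1+\sum_j\binom kj a_j^2\rho^j\ \equiv\ S(\rho)\enspace .
\]
If $R$ denotes the average of $n$ independent uniform signs, it follows that
\begin{equation}\label{eq:ratio}
\ex[X^2]/\ex[X]^2=\ex[S(R)^m]\enspace .
\end{equation}
The large deviations of $R$ are governed by the function
\begin{equation}\label{eq:I}
I(\rho)=\frac{(1+\rho)\log(1+\rho)+(1-\rho)\log(1-\rho)}2
=\sum_{i\ge1}\frac{\rho^{2i}}{2i(2i-1)}\enspace .
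\end{equation}
Say that $\alpha>0$ is \emph{admissible} if, for some $a_j$
obeying~\eqref{eq:norm},
\begin{equation}\label{eq:adm}
\alpha\log S(\rho)\le I(\rho)\qquad\mbox{for all }\rho\in[0,1]\enspace .
\end{equation}

Let $\alpha$ be admissible, let $0<\theta<1$, and take
$m=\lfloor\theta\alpha n\rfloor$. The functions $S$ and $I$ are even and $S\ge1$,
so $S(R)^m\le e^{\theta nI(R)}$. By Chernoff's bound,
$\Pr[nI(R)>t]\le2e^{-t}$ for $t\ge0$. Thus
\[
\ex[S(R)^m]\le1+\int_0^\infty\theta e^{\theta t}\cdot2e^{-t}\,dt=\frac{1+\theta}{1-\theta}\enspace .
\]
By~\eqref{eq:ratio} and the Cauchy--Schwarz inequality,
$\Pr[X\ne0]\ge(1-\theta)/(1+\theta)$. Hence $\nae_k\ge\theta\alpha$ for all
$\theta<1$, and Theorem~\ref{thm:compare} gives
\begin{equation}\label{eq:crit}
r_k\ge2\alpha\qquad\mbox{for every admissible }\alpha\enspace .
\end{equation}

We will prove the following three lemmas.

\begin{lemma}\label{lem:large}
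For $k\ge8$, the number $t_k/2$ is admissible.
\end{lemma}

\begin{lemma}\label{lem:small}
For $k=4,5,6,7$, the numbers $4.52$, $10.115$, $21.24$, $43.45$, respectively,
are admissible.
\end{lemma}

\begin{lemma}\label{lem:xor}
We have $\xor_3\ge0.9179$.
\end{lemma}

These lemmas imply Theorems~\ref{thm:main} and~\ref{thm:sharp}. For $k\ge8$,
\eqref{eq:crit} and Lemma~\ref{lem:large} give $r_k\ge t_k>2^k\log2-1.86$. For
$4\le k\le7$, \eqref{eq:crit} and Lemma~\ref{lem:small} give the numerical bounds
of Theorem~\ref{thm:sharp}. For $k=3$, Theorem~\ref{thm:compare} and
Lemma~\ref{lem:xor} give $r_3\ge4\times0.9179>3.67$. Finally, for $k=3,\dots,7$
the larger of $t_k$ and $2^k\log2-2.1$ is below $3.45$, $9.00$, $20.09$, $42.30$,
$86.78$, respectively, and so below the numerical bound.

\section{Proof of Lemma~\ref{lem:tie}}\label{sec:tie}

We turn the tied formula into the free one by untying one block at a time. It is
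enough to show that untying a block $B$ does not decrease the probability of
satisfiability. Condition on the clauses outside $B$, which are independent of
those in $B$, and let $\mathcal S$ be the set of assignments that satisfy them.

If $\mathcal S$ is empty, then the formula is unsatisfiable whatever happens in
$B$. If some member of $\mathcal S$ satisfies all of $B$, then the formula is
satisfiable whatever happens in $B$.

In the remaining case, $\mathcal S$ is nonempty and each of its members falsifies
exactly one clause of $B$. When $B$ is tied, the formula is satisfiable precisely
if $B$ is absent, which has probability $1-p$. When $B$ is untied, fix
$\sigma\in\mathcal S$. The one clause of $B$ that $\sigma$ falsifies is absent
with probability $1-p$, and then $\sigma$ satisfies the formula. \qed

\section{Proof of Lemma~\ref{lem:large}}\label{sec:large}

Let $N=2^{k-1}$ and take every $a_j$ equal to $1/(N-1)$, which
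satisfies~\eqref{eq:norm}. Write $\rho=1-2x$ with $0\le x\le1/2$, and set
\[
u(x)=(1-x)^k+x^k\enspace ,\qquad h(x)=-x\log x-(1-x)\log(1-x)\enspace .
\]
Then $I(\rho)=\log2-h(x)$. The polynomial $P(\rho)=\sum_j\binom kj\rho^j$ equals
$Nu(x)-1$, so
\begin{equation}\label{eq:S}
S(\rho)=1+\frac{P(\rho)}{(N-1)^2}=\frac N{N-1}\left(1-\frac{1-u(x)}{N-1}\right)\enspace .
\end{equation}
Put $\eta=k^22^{-k}$, which is at most $1/4$, and
\[
\alpha=\frac{t_k}2=\left(N-\frac12\right)\log2-\frac{1+2\eta/3}2\enspace ,\qquad
\kappa=\frac\alpha{N-1}=\log2-\frac{1+2\eta/3-\log2}{2^k-2}\enspace .
\]
Since $k\ge8$,
\begin{equation}\label{eq:kappa}
0.69<\log2-2^{-k-1}<\kappa<\log2\enspace .
\end{equation}

We first treat $\rho\le3/4$. The ratio $P(\rho)/\rho^2$ is increasing. Also,
$P(3/4)=Nu(1/8)-1\le(N-1)u(1/8)$, and $u(1/8)\le(7/8)^8+8^{-8}<0.35$. By the
first expression in~\eqref{eq:S},
\[
\alpha\log S(\rho)\le\frac{\kappa P(\rho)}{N-1}
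\le\frac{16}9\times0.35\,\kappa\,\rho^2\le\frac{\rho^2}2\le I(\rho)\enspace .
\]

Now let $\rho\ge3/4$, that is, $x\le1/8$. Write $L=\log(N/(N-1))$. The second
expression in~\eqref{eq:S} gives $\alpha\log S(\rho)\le\alpha L-\kappa(1-u(x))$.
Thus it suffices to prove that
\begin{equation}\label{eq:goal}
f(x)\equiv h(x)-\kappa(1-u(x))\ \le\ \log2-\alpha L\equiv\Delta\enspace .
\end{equation}
The inequality $1/\log(1+z)\ge1/z+1/2-z/12$, at $z=1/(N-1)$, gives
$1/L\ge N-1/2-1/(12(N-1))$. As $L\ge1/N$, we get
\begin{equation}\label{eq:Delta}
\Delta=L\left(\frac{\log2}L-\alpha\right)
\ge2^{-k}\left(1+\frac{2\eta}3-\frac{\log2}{6(N-1)}\right)
\ge2^{-k}(1+0.66\,\eta)\enspace .
\end{equation}

If $1/k\le x\le1/8$, then $u(x)\le e^{-1}+8^{-8}<0.37$ and $h(x)\le h(1/8)<0.38$.
Hence $f(x)<0.38-0.69\times0.63<0$, and~\eqref{eq:goal} holds. It also holds at
$x=0$, where $f$ vanishes.

We are left with $0<x\le1/k$. Since $u''\le k(k-1)$, we have
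$u(x)\le1-kx+\binom k2x^2$. We also have $h(x)\le x(1-\log x)$. Let
\[
\delta=e^{-\kappa k}\enspace ,\qquad \beta=\kappa\binom k2\delta\enspace ,\qquad y=x/\delta\enspace .
\]
In this notation the two bounds give
\begin{equation}\label{eq:fy}
f(x)\le\delta y\,(1-\log y+\beta y)\enspace .
\end{equation}
By~\eqref{eq:kappa},
\begin{equation}\label{eq:db}
\delta\le2^{-k}e^{\eta/16}\le2^{-k}(1+0.064\,\eta)\enspace ,\qquad
\beta\le0.353\,\eta\enspace ,\qquad 4\beta\le0.353\enspace .
\end{equation}

The last factor in~\eqref{eq:fy} is convex in $y$. At $y=4$ it is at most
$1-\log4+0.353<0$. At $x=1/k$ it equals $1+\log k-\kappa(k+1)/2$, which is
negative for $k\ge8$ because $\kappa>0.69$. So $f(x)<0$ for $4\delta\le x\le1/k$.

For $y\le4$ we use the standard inequality
$y\log y-y+1\ge3(y-1)^2/(2y+4)$, whose right side is then at least $(y-1)^2/4$.
With~\eqref{eq:fy} and~\eqref{eq:db}, it yields
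\begin{align*}
f(x)&\le\delta\left(1-\frac{(y-1)^2}4+\beta y^2\right)
\le\delta\left(1+\frac \beta{1-4\beta}\right)\\
&\le2^{-k}(1+0.064\,\eta)(1+0.546\,\eta)\le2^{-k}(1+0.62\,\eta)\enspace .
\end{align*}
By~\eqref{eq:Delta} this is less than $\Delta$, which completes the proof
of~\eqref{eq:goal}. \qed

\section{Bounds for specific values of $k$}\label{sec:small}

\subsection{Proof of Lemma~\ref{lem:small}}

For $k\le7$, condition~\eqref{eq:adm} can be checked by evaluating one function
at two points. For $0<q<1$ let
\[
G(q)=\frac{\exp\bigl(I(\sqrt q)/\alpha\bigr)-S(\sqrt q)}q\enspace .
\]
By continuity, \eqref{eq:adm} follows once $G\ge0$ on $(0,1)$.

By~\eqref{eq:I}, $\exp(I(\sqrt q)/\alpha)$ is a power series in $q$ with
nonnegative coefficients and constant term $1$. The function $S(\sqrt q)$ is a
polynomial in $q$ of degree at most $3$, also with constant term $1$. Hence $G$
extends analytically to $q=0$, and $G'''\ge0$ on $[0,1)$.

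Fix $q_0\in(0,1)$. Let $H$ be the polynomial of degree at most $2$ with
$H(0)=G(0)$, $H(q_0)=G(q_0)$ and $H'(q_0)=G'(q_0)$. By the remainder formula for
Hermite interpolation, for each $q\in[0,1)$ there is $\xi\in[0,1)$ such that
\[
G(q)-H(q)=\frac{G'''(\xi)}6\,q\,(q-q_0)^2\ge0\enspace .
\]
The discriminant of $H$ is
$\bigl[(q_0G'(q_0)-2G(q_0))^2-4G(0)G(q_0)\bigr]/q_0^2$. Therefore $H$ is
everywhere positive, and $\alpha$ is admissible, provided that
\begin{equation}\label{eq:cert}
G(0)>0\enspace ,\qquad G(q_0)>0\enspace ,\qquad
D\equiv\frac{(q_0G'(q_0)-2G(q_0))^2}{4\,G(0)\,G(q_0)}<1\enspace .
\end{equation}
With $\rho_0=\sqrt{q_0}$, the value $G(q_0)$ comes from the definition of $G$,
and
\[
G(0)=\frac1{2\alpha}-\binom k2a_2^2\enspace ,\qquad
q_0G'(q_0)=\frac1{2\rho_0}\left(\frac{e^{I(\rho_0)/\alpha}}{2\alpha}
\log\frac{1+\rho_0}{1-\rho_0}-S'(\rho_0)\right)-G(q_0)\enspace .
\]
In the table below, the entries above the middle line are exact choices, and they
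satisfy~\eqref{eq:norm}. The entries below it are rounded.
\[
\begin{array}{c|cccc}
k&4&5&6&7\\ \hline
\alpha&4.52&10.115&21.24&43.45\\
a_2&0.13&0.062&0.0308&0.0154\\
a_4&0.22&0.076&0.0334&0.016\\
a_6&&&0.037&0.1166/7\\
\rho_0&0.8&0.9&0.96&0.98\\ \hline
I(\rho_0)&0.36806421&0.49463194&0.59510807&0.63714565\\
S(\rho_0)&1.08472064&1.05008457&1.02839805&1.01476806\\
G(0)&9.22\cdot10^{-3}&1.10\cdot10^{-2}&9.31\cdot10^{-3}&6.53\cdot10^{-3}\\
G(q_0)&1.82\cdot10^{-4}&3.91\cdot10^{-5}&1.78\cdot10^{-5}&4.02\cdot10^{-6}\\
G'(q_0)&1.97\cdot10^{-3}&-4.35\cdot10^{-4}&5.35\cdot10^{-4}&-2.00\cdot10^{-4}\\
D&0.12&0.11&0.32&0.38
\end{array}
\]
Condition~\eqref{eq:cert} holds in each column. \qed

\subsection{Proof of Lemma~\ref{lem:xor}}

We quote the threshold for random $3$-XORSAT, due to Dubois and
Mandler~\cite{DM}; see also Pittel and Sorkin~\cite{PS}. Take
$\lfloor\alpha n\rfloor$ independent equations modulo $2$, each on a uniformly
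random set of three distinct variables and with a uniformly random right-hand
side. The system is w.h.p.\ solvable if
\[
\alpha<\frac{s}{3(1-e^{-s})^2}=0.91793\ldots\enspace ,
\]
where $s=2.149\ldots$ is the positive root of $s(1-e^{-s})=3(1-e^{-s}-se^{-s})$.

Our XOR constraints may repeat a variable. The probability that none of
$\lfloor\alpha n\rfloor$ of them does so tends to $e^{-3\alpha}$, and given this
event they form the system just described. So for $\alpha=0.9179$ they are
satisfiable with uniformly positive probability. \qed

\section{Conclusions}\label{sec:conc}

Tying complementary clauses together restores the symmetry that the second moment
method needs, at a cost that stays bounded as $k$ grows. This gives a lower bound
within $1$ of the threshold for every $k\ge3$. The last inequality of
Theorem~\ref{thm:compare} also shows that $2^{-k}r_k$ is nondecreasing. The
argument is not constructive, so $3.52$ remains the best density we know of that
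is backed by the analysis of an algorithm for $k=3$.

The comparison with NAE formulas cannot give the exact threshold for large $k$.
Coja-Oghlan and Panagiotou~\cite{CP12} located the NAE threshold at
$2^{k-1}\log2-(\log2)/2-1/4+o(1)$, so $r_k-2\nae_k$ tends to $(\log2)/2$. Still,
any better bound for $\nae_k$ now carries over to $r_k$, doubled. For instance,
$\nae_3\ge1.84$ would improve our bound on $r_3$.

We close with two questions.
\begin{enumerate}
\item Can the gain from untying the blocks be bounded from below, so as to
recover the missing $(\log2)/2$ with an explicit error term?
\item Does $r_k$ equal the cavity prediction for every $k\ge3$? By~\cite{AV},
only the lower bound is missing.
\end{enumerate}

\end{document}
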